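\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lgl}{\mathfrak l}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{\bf The density of states of the 2D and 3D Anderson model at weak disorder via a random transfer operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
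Disertori, Lohmann and Sodin derived a pointwise semicircle law for one-dimensional band matrices from a transfer operator whose top eigenvalue is fixed by a symmetry, so that crude bounds suffice for the rest of its spectrum.

We study the corresponding problem for the Anderson model on $\Z^2$ and $\Z^3$ with a Gaussian potential of strength $\lambda$. Away from finitely many energies, we prove that the density of states converges uniformly to the free one as $\lambda\to0$. In particular it stays bounded, whereas the Wegner bound diverges as $1/\lambda$. We also prove the Born approximation for the self-energy on the real axis, and exponential decay of the averaged Green function at a rate polynomial in $\lambda$. The main step is a local law at distance $\lambda^K$ from the real axis, for every $K$.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{The Anderson model}
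We consider the random operator
\[
(Hf)(x)=(\Delta f)(x)+\lambda v_xf(x),\qquad (\Delta f)(x)=\sum_{y\sim x}f(y),\qquad x\in\Z^d,
\]
where the $v_x$ are independent standard Gaussian variables and $\lambda>0$ is small. The symbol of $\Delta$ is $\omega(k)=2\sum_j\cos k_j$. For $z=E+i\eta$, $\eta>0$, put $G(z)=(H-z)^{-1}$ and $G^0(z)=(\Delta-z)^{-1}$. A particle is scattered about once in time $\lambda^{-2}$, and perturbation theory loses control of $G$ when $\eta$ is much smaller than $\lambda^2$.

\paragraph{Localization length}
Schlag, Shubin and Wolff \cite{SSW} showed that for $d=2$ the localization length is at least $\lambda^{-2+\eps}$. Diffusion up to time $\lambda^{-2-c}$, with a small $c>0$, was established by Erd\H os, Salmhofer and Yau \cite{ESY} for $d\ge3$. Black, Drogin and Hern\'andez \cite{BDH} proved a local law and diffusion for $\eta\ge\lambda^{2+c}$ and all $d\geq2$. Much smaller scales have been reached for band matrices \cite{YY,DYYY,LY}. For uniformly distributed potentials, two recent preprints establish absolutely continuous spectrum at weak disorder for $d\ge3$ \cite{OA1}, and pure point spectrum at every disorder for $d=2$ \cite{OA2}.

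\paragraph{Density of states}
Our subject is the average $\mc G_{xy}(z)=\E\,G_{xy}(z)$ at $\eta=0$. It determines the density of states $\rho_\lambda$ and the self-energy $\Sigma$:
\[
\rho_\lambda(E)=\frac1\pi\Im\,\mc G_{00}(E+i0),\qquad
\hat{\mc G}(k,z)=\sum_y\mc G_{0y}(z)e^{ik\cdot y}=\frac1{\omega(k)-z-\Sigma(k,z)} .
\]
The physical theory of weak disorder starts from the Born approximation
\[
\Sigma(k,E+i0)\approx\lambda^2m(E),\qquad m(E)=G^0_{00}(E+i0),
\]
which gives $\rho_\lambda\approx\rho_0$. Wegner's estimate \cite{We} only gives $\rho_\lambda\le C/\lambda$. For $d\geq2$ it is a long-standing problem to prove even that $\rho_\lambda(E)$ stays bounded as $\lambda\to0$; see \cite{Sch,Sp} for background.

The \emph{integrated} density of states is known to be H\"older continuous uniformly in $\lambda$; see \cite{Sch,HKS} and the recent \cite{FH}. The averaged Green function in $d=2$ was studied with a cutoff $\eta$ close to $\lambda^2$ in \cite{Po,MPR}. Weak disorder results at $\eta=0$ are available for $d=1$ \cite{CK} and for the exactly solvable Cauchy potential \cite{Ll}. The regularity theorems of \cite{CFS,DKM} concern strong disorder or regions of localization. We are not aware of an earlier bound uniform in $\lambda$ for any potential of finite variance on $\Z^2$.

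\paragraph{Supersymmetry and Ward identities}
For Gaussian band matrices the corresponding problem was solved by supersymmetric methods \cite{DPS,DL,SS,DLS}. The idea of \cite{DLS} is that a symmetry fixes the top eigenvalue of the transfer operator \emph{exactly}. The error of an approximate solution then has no component in the top direction, and an elementary bound on the complement controls it. That bound is obtained by comparing the non-self-adjoint kernel with its absolute value.

The Anderson model in $d\geq2$ has no transfer operator in space that is simple enough for this. We work across scales instead, and need no Grassmann variables. We reveal the disorder gradually, and consider the kernels $P_{xy}=r|G_{xy}|^2$ and $S_{xy}=rG_{xy}^2$, where $r$ is the variance not yet revealed. The Ward identity plays a role similar to that of supersymmetry. It pins the top eigenvalue of $P$, which allows us to rewrite the error made at each scale as an operator that annihilates constants. Such an error is not amplified at later scales (Lemma~\ref{l:const}). The non-self-adjoint $S$ is controlled through its absolute value $P$ (Proposition~\ref{p:gap}).

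Several ingredients are borrowed. Flows along random characteristics appear in \cite{vSW}. The equation $\dot P=P^2-P$ is the lowest level of the loop hierarchy of Yau and Yin \cite{YY}, and the vanishing of errors on constants is akin to the sum-zero property of \cite{YYY,YY}. Matrix concentration and $\ell^4$ norms of the resolvent were brought to the Anderson model by Black, Drogin and Hern\'andez; see \cite{BDH}. Section~\ref{s:deform} combines a complex shift of the potential, as in \cite{CFS}, with the usual expansion in good and bad boxes.

\paragraph{Pointwise estimates}
From now on $d\in\{2,3\}$, and $I$ is a compact interval with
\[
I\subset(-4,4)\setminus\{0\}\quad(d=2),\qquad I\subset(-6,6)\setminus\{0,\pm2\}\quad(d=3).
\]

\begin{thm}\label{t:1}
Let $\eps>0$. For $\lambda\le\lambda_0(I,\eps)$, all $E\in I$ and all $k$,
\[
|\rho_\lambda(E)-\rho_0(E)|\le\lambda^{1-\eps},\qquad
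|\Sigma(k,E+i0)-\lambda^2m(E)|\le\lambda^{3-\eps}.
\]
\end{thm}

Together with Wegner's estimate, this shows that the integrated density of states is Lipschitz on $I$ with a constant independent of $\lambda>0$. The boundary values in Theorem~\ref{t:1} exist by the next result.

\begin{thm}\label{t:2}
Let $\alpha>4$ if $d=2$, and $\alpha>10$ if $d=3$. For $\lambda\le\lambda_0(I,\alpha)$ and $E\in I$, the function $\mc G_{xy}$ continues analytically from the upper half-plane to the disc $|z-E|<\lambda^\alpha$, where
\[
|\mc G_{xy}(z)|\le\lambda^{-C(\alpha)}\exp\big(-\lambda^{1+\alpha/2}|x-y|\big).
\]
\end{thm}

Both theorems rest on a local law at all polynomial scales.

\begin{thm}\label{t:3}
Let $K\ge2$ and $\eps,D>0$, and let $\lambda\le\lambda_0(I,K,\eps,D)$. Let $z=E+i\eta$ with $E\in I$ and $\lambda^K\le\eta\le\lambda^2$, and put $z_0=z+\lambda^2m(E)$.
\begin{enumerate}
\item For any $x,y$, with probability at least $1-\lambda^D$,
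\begin{align}
|G_{xy}(z)-G^0_{xy}(z_0)|&\le\lambda^{1-\eps},\label{e:loc}\\
|G_{xy}(z)|&\le\lambda^D\quad\text{if }|x-y|\ge\lambda^{-1-\eps}\eta^{-1/2}.\label{e:range}
\end{align}
\item For all $k$,
\begin{equation}\label{e:av}
\Big|\hat{\mc G}(k,z)-\frac1{\omega(k)-z_0}\Big|\le\lambda^{1-\eps}\,\Im\frac1{\omega(k)-z_0}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
A normalized eigenfunction with eigenvalue within $\eta$ of $E$ satisfies $|\psi(0)|^2\le2\eta\Im G_{00}(E+i\eta)$. Apply \eqref{e:loc} on a net of energies. With probability at least $1-\lambda^D$, every normalized eigenfunction with eigenvalue in $I$ then has $|\psi(0)|^2\le C\lambda^K$. In this sense the localization length on $\Z^2$ exceeds every power of $1/\lambda$.
\end{rem}

\begin{rem}
We know \cite{OA1} only through its statement, and for $d=3$ its estimates may overlap with ours. The main case here is $d=2$, where localization is expected to rule out any local law that reaches the real axis.
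\end{rem}

\begin{rem}
The exponents are not expected to be optimal. The error in $\rho_\lambda$, the radius of analyticity and the decay rate should all be of order $\lambda^2$, and we do not prove this. The argument of Section~\ref{s:deform} requires $d<4$.
\end{rem}

\paragraph{Plan of the paper}
Section~\ref{s:flow} introduces the flow and the transfer operator. Section~\ref{s:ana} analyses this operator by an induction over finitely many scales. Theorem~\ref{t:3} follows in Section~\ref{s:away}. In Section~\ref{s:deform} we pass to the real axis and prove Theorems~\ref{t:1} and \ref{t:2}.

We write $|\cdot|$ for the maximum norm of positions and momenta. We often use the Combes--Thomas bound (see \cite{AW})
\begin{equation}\label{e:CT}
|G_{xy}(E+i\eta)|\le2\eta^{-1}e^{-c\eta|x-y|},\qquad0<\eta\le1,
\end{equation}
which holds for every real potential, on $\Z^d$, on a torus, and on their subsets.

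\section{Flow representation and the Ward identity}\label{s:flow}

In Sections~\ref{s:flow}--\ref{s:away} we fix $I$, $K$ and $\eps_0\in(0,\frac1{100})$, take $z,z_0$ as in Theorem~\ref{t:3}, and write $m=m(E)$ and $\lgl=|\log\lambda|$. All estimates are uniform in $z$ and hold for sufficiently small $\lambda$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its complement has probability at most $\lambda^D$ for small $\lambda$. Intersections of polynomially many such events are taken without comment.

We work on the torus $\T=(\Z/N\Z)^d$ with $N=\lceil\lambda^{-10K}\rceil$. A vector placed between two matrices stands for a diagonal matrix. For a matrix, $\|\cdot\|$ is the operator norm on $\ell^2$ and $\|\cdot\|_\infty$ the operator norm on $\ell^\infty$. We denote by $\Omega_R$ the Fourier multiplier with symbol $\min(1,R^2|k|^2)$.

\subsection{Stochastic representation}

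Set
\[
r_*=\frac{\eta}{\Im m},\qquad r_0=\lambda^2+r_*,\qquad r=r_t=r_0e^{-t},\qquad T=\log\frac{r_0}{r_*}\le K\lgl,\qquad \kappa=\lgl^2 .
\]
Note that $r_0\asymp\lambda^2$. Let $B_x(t)=\int_0^t\sqrt{r_u}\,d\beta_x(u)$, with independent standard Brownian motions $\beta_x$. Then $B(T)$ has the law of $\lambda v$. For $0\le t\le T$ define a matrix $G=G(t)$ and vectors $\zeta,\xi$ by
\begin{equation}\label{e:flow}
\begin{gathered}
G=(\Delta+B-z+r_*m-r\zeta)^{-1},\qquad \xi_x=G_{xx}-\zeta_x,\\
\dot\zeta=(\kappa-1)\xi,\qquad\zeta_x(0)=m .
\end{gathered}
\end{equation}
The number $z-r_*m$ is real. As long as $\Im\zeta_x>0$ for all $x$, we have $\Im G_{xx}>0$, and hence $\Im\zeta_x\ge e^{-\kappa t}\Im m$. So this ordinary differential equation has a unique adapted solution on $[0,T]$.

The term $-r\zeta$ stands in for the disorder not yet revealed, much as the translation to the saddle does in a supersymmetric integral. The equation for $\zeta$ pushes it towards self-consistency. Initially $G(0)=(\Delta-z_0)^{-1}$, and $G(T)$ is close to $(H-z)^{-1}$ if $\zeta(T)$ is close to $m$.

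\subsection{Transfer operator}

The matrix $G$ is symmetric, so $G^*=\bar G$. Define
\[
P_{xy}=r|G_{xy}|^2,\quad S_{xy}=rG_{xy}^2,\quad \mc L=\operatorname{diag}(P\one)-P,\quad
s=S\one,\quad q_x=r\sum_y|G_{xy}|^4 .
\]
Thus $\mc L$ is the graph Laplacian with conductances $P_{xy}$: for real $f$,
\[
\langle f,\mc Lf\rangle=\tfrac12\sum_{x,y}P_{xy}(f_x-f_y)^2 .
\]
The Ward identity reads
\begin{equation}\label{e:ward}
\Im G=rG(\Im\zeta)G^*=rG^*(\Im\zeta)G,\qquad\text{whence}\qquad P\,\Im\zeta=\Im\zeta+\Im\xi .
\end{equation}
When $\xi=0$ it exhibits a positive eigenfunction of $P$ with eigenvalue exactly $1$.

The diagonal of $G^{-1}$ has differential $dB_x+r(G_{xx}-\kappa\xi_x)\,dt$. In It\^o's formula the term $rG_{xx}$ cancels the second order correction, and we get
\begin{equation}\label{e:dG}
dG=-G\,dB\,G+\kappa r\,G\xi G\,dt .
\end{equation}
Further applications of It\^o's formula, with $s_x=r(G^2)_{xx}$, give
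\begin{align}
d\xi_x&=\big(\xi+\kappa(S-1)\xi\big)_x\,dt-(G\,dB\,G)_{xx},\label{e:dxi}\\
ds_x&=\big((S-1)s\big)_x\,dt+2\kappa r^2(G^2\xi G)_{xx}\,dt-2r(G^2\,dB\,G)_{xx},\label{e:ds}\\
dP&=(P^2-P)\,dt+\mc R\,dt+d\mc M,\label{e:dP}
\end{align}
where
\[
\mc R_{xy}=2\kappa r^2\,\Re\big[\bar G_{xy}(G\xi G)_{xy}\big],\qquad
d\mc M_{xy}=-2r\sum_a\Re\big[G_{xa}\bar G_{xy}G_{ay}\big]\,dB_a .
\]

\subsection{Some useful bounds}

The \emph{rate} of a martingale $Y=\sum_a\int A_a\,d\beta_a$ is $\sum_a|A_a|^2$ if it is scalar, and $\|\sum_aA_a^2\|$ if the $A_a$ are real symmetric matrices. A real continuous martingale starting at $0$ satisfies
\begin{equation}\label{e:expm}
\mathbb P\big(\sup Y\ge u,\ \langle Y\rangle_T\le b\big)\le e^{-u^2/2b}.
\end{equation}
The matrix case is similar (cf.\ \cite{Tr}). The second derivative of $\tr e^Y$ in the direction $A$ is at most $\tr(e^YA^2)$. So if the rate is at most $b$, then $e^{-\gamma^2bt/2}\tr e^{\pm\gamma Y}$ is a supermartingale for each $\gamma>0$, and $\mathbb P(\sup\|Y\|\ge u)\le2N^de^{-u^2/2bT}$. In both cases, for deterministic $b$,
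\begin{equation}\label{e:mart}
\text{rate}\le b\quad\Longrightarrow\quad\sup_{t\le T}\|Y(t)\|\le\lgl^2\sqrt b\quad\text{w.o.p.}
\end{equation}

Put $\delta=\lambda^{1-\eps_0}$ and $q_*=\lambda^{2-\eps_0}$. Let $\tau$ be the first time in $[0,T]$ at which one of the inequalities
\begin{equation}\label{e:tau}
\max_xq_x<q_*,\qquad\|\xi\|_\infty<\delta,\qquad\|\zeta-m\one\|_\infty<\delta,\qquad\|s\|_\infty<\tfrac14
\end{equation}
fails, with $\tau=\infty$ if there is none. They hold at $t=0$ by Lemma~\ref{l:free} below.

\begin{lemma}\label{l:basic}
For $t\le\tau\wedge T$ the following hold.
\begin{enumerate}
\item[(a)] $\|G\|\le C/r$ and $\|P\one-\one\|_\infty\le C\delta$. Hence $\|P\|\le\|P\|_\infty=\|S\|_\infty\le1+C\delta$, and $\sum_y|G_{xy}|^2\le2/r$.
\item[(b)] If $\|w\|_\infty\le1$, each row and column $f$ of $GwG$ or $Gw\bar G$ satisfies
\[
\|f\|_\infty\le Cr^{-1},\qquad\|f\|_2\le Cr^{-3/2},\qquad\|f\|_4\le Cr^{-5/4}.
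\]
\item[(c)] $\|\mc R\|\le\|\mc R\|_\infty\le C\kappa\delta$ and $r^2|(G^2\xi G)_{xx}|\le C\delta$.
\item[(d)] The martingale part of $G_{xy}$ has rate at most $q_*$. The following have rates at most $C\sqrt{q_*}$: the martingale part of $s_x$; each entry of $\int d\mc M\,w$, for real adapted $w$ with $\|w\|_\infty\le1$; and the matrix $\mc M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{e:ward}, since $\Im\zeta_x=\Im m+O(\delta)$, $\Im m\geq c$, and $P$ has nonnegative entries. In (b), the first bound is Cauchy--Schwarz, the second uses $\|G\|\le C/r$, and the third follows from $\|f\|_4^2\le\|f\|_2\|f\|_\infty$. Part (c) follows from (a), (b) and Cauchy--Schwarz.

The rate for $G_{xy}$ is $r\sum_a|G_{xa}|^2|G_{ay}|^2\le q_*$. The next two rates are at most
\[
4r^3\sum_a|G_{xa}|^2|f_a|^2\le4r^3(q_*/r)^{1/2}\|f\|_4^2\le C\sqrt{q_*},
\]
where $f$ is the $x$-th column of $G^2$ or of $Gw\bar G$.

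Finally, let $D_a$ be the diagonal matrix with entries $G_{xa}$, and let $A_a=D_aG^*D_a$. Then $d\mc M=-r\sum_a(A_a+A_a^*)\,dB_a$. We have
\[
\|D_aG\|^2\le\|G\|\,\big\||D_a|^2G\big\|_{\HS}\le\frac Cr\Big(\frac{q_*}r\cdot\frac2r\Big)^{1/2}\le\frac{C\sqrt{q_*}}{r^2},
\]
and the same holds for $D_aG^*$. Therefore
\[
(A_a+A_a^*)^2\le2(A_aA_a^*+A_a^*A_a)\le C\sqrt{q_*}\,r^{-2}|D_a|^2 .
\]
Since $\sum_a|D_a|^2\le2/r$, the rate $r^3\|\sum_a(A_a+A_a^*)^2\|$ is at most $C\sqrt{q_*}$.
\end{proof}

\subsection{The free resolvent}

\begin{lemma}\label{l:free}
At $t=0$ we have $\|\xi\|_\infty+\|s\|_\infty\le C\lambda^2$, $\ q_x\le C\lgl^5\lambda^2$, and $\mc L\ge c\,\Omega_{1/r_0}$.
\end{lemma}

\begin{proof}
Since $\Im z_0\asymp r_0$, the bound \eqref{e:CT} lets us compute on $\Z^d$. The errors are smaller than any power of $\lambda$. They are harmless in the last claim too, because both symbols vanish at $k=0$ and that of $\Omega_{1/r_0}$ is at least $N^{-2}$ at the other momenta of $\T$.

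Let $I'$ be an admissible interval containing $I$ in its interior. For $a\in I'$ the level set $\{\omega=a\}$ is a smooth hypersurface. It carries the smooth measure $\sigma_a$ obtained by disintegrating $dk/(2\pi)^d$, of mass $\rho_0(a)>0$. As $\rho_0$ is smooth on $I'$, the derivative $\partial_zG^0_{00}$ is bounded in the upper half-plane near $I$. This gives the first claim, because $\xi_x=G^0_{00}(z_0)-m$ and $s_x=r_0\,\partial_zG^0_{00}(z_0)$.

\emph{The bound on $q$.} The second fundamental form of $\{\omega=a\}$ vanishes nowhere. Indeed, up to a nonzero factor it is the restriction of $Q(u)=\sum_ju_j^2\cos k_j$ to the hyperplane $\sum_ju_j\sin k_j=0$. For $d=2$ its value at $(\sin k_2,-\sin k_1)$ is $\frac a2(1-\cos k_1\cos k_2)\ne0$. For $d=3$, suppose that it vanishes. Then $\sum_j u_j\sin k_j$ divides $Q$, so $Q$ is degenerate and some $\cos k_j$ is zero. Now $Q$ does not involve $u_j$ but its factor does. This forces $Q=0$, hence $a=0$, which is excluded.

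The standard decay estimate for a hypersurface whose second fundamental form does not vanish \cite[Ch.~VIII, \S3.2]{St} gives $|\hat\sigma_a(y)|\le C(1+|y|)^{-1/2}$, uniformly in $a\in I'$. Also,
\[
\sum_{|y|\le R}|\hat\sigma_a(y)|^2\le CR\qquad(R\ge1).
\]
To see this, majorize the cutoff by a Gaussian, pass to momentum space, and use that $\sigma_a$ gives mass $O(u^{d-1})$ to balls of radius $u$. Summing over dyadic shells, we get $\sum_{|y|\le1/r_0}|\hat\sigma_a(y)|^4\le C\lgl$.

Let $\chi$ be a smooth cutoff supported in $I'$ and equal to $1$ near $I$. Up to a term that decays rapidly in $y$, uniformly in $\lambda$,
\[
G^0_{0y}(z_0)=\int\frac{\chi(a)\hat\sigma_a(y)}{a-z_0}\,da .
\]
Minkowski's inequality gives $\sum_{|y|\le1/r_0}|G^0_{0y}|^4\le C\lgl^5$. For $|y|>1/r_0$ we have $|G^0_{0y}|^2\le C\lgl^2r_0$, while $\sum_y|G^0_{0y}|^2\le C/r_0$. This proves the second claim.

\emph{The bound on $\mc L$.} Put $h(p)=\omega(p+k)-\omega(p)$. By Plancherel, the symbol of $\mc L$ at $k$ is
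\[
\frac{r_0}2\int\frac{h(p)^2}{|\omega(p)-z_0|^2\,|\omega(p)+h(p)-z_0|^2}\,\frac{dp}{(2\pi)^d}.
\]
Keep only the region $|\omega(p)-\Re z_0|\le r_0$. Since $|h|\le C|k|$, the symbol is at least
\[
c\min_{a\in I'}\int\min\Big(1,\frac{h^2}{r_0^2}\Big)d\sigma_a\ge c\min\Big(1,\frac{|k|^2}{r_0^2}\Big)\,\min_{a\in I'}\frac1{|k|^2}\int h^2\,d\sigma_a .
\]
Now $h=-2\sum_j[\sin k_j\sin p_j+(1-\cos k_j)\cos p_j]$. By reflection symmetry, the functions $\sin p_j$ are orthogonal in $L^2(\sigma_a)$ to each other and to the cosines. By permutation symmetry, $2\cos p_j$ has mean $a/d\ne0$. Hence
\[
\int h^2\,d\sigma_a\ge c\sum_j\big[\sin^2k_j+(1-\cos k_j)^2\big]\ge c|k|^2.\qedhere
\]
\end{proof}

\section{Analysis of the transfer operator}\label{s:ana}

Our aim is to show that $\tau=\infty$ w.o.p. In Section~\ref{s:gap} we show that the last three inequalities in \eqref{e:tau} hold as long as the first does. The first is then obtained from a lower bound on $\mc L$, which we carry from scale to scale.

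\subsection{Spectral bound}\label{s:gap}

\begin{prop}\label{p:gap}
For $t\le\tau\wedge T$ we have $\frac12(S+S^*)\le\frac34$.
\end{prop}

\begin{proof}
The Hermitian part of $S$ is the real matrix $\Re S$, so it suffices to consider real $f$. The matrix $P-\Re S$ has entries $2r(\Im G_{xy})^2$. It is positive semidefinite by \eqref{e:ward} and the Schur product theorem. Thus
\[
\langle f,\Re S\,f\rangle\le\langle f,Pf\rangle\le(1+C\delta)\|f\|_2^2-\langle f,\mc Lf\rangle .
\]
On the other hand $|S_{xy}|=P_{xy}$, so
\[
\langle f,\Re S\,f\rangle=\sum_x\Re s_x\,f_x^2-\tfrac12\sum_{x,y}\Re S_{xy}(f_x-f_y)^2\le\tfrac14\|f\|_2^2+\langle f,\mc Lf\rangle .
\]
Take the average of the two inequalities.
\end{proof}

\begin{cor}\label{c:stab}
W.o.p., for all $t\le\tau\wedge T$,
\[
\|\xi\|_\infty+\|\zeta-m\one\|_\infty+\max_{x,y}|G_{xy}(t)-G_{xy}(0)|\le\delta/2,\qquad\|s\|_\infty\le\tfrac18 .
\]
\end{cor}

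\begin{proof}
Suppose that $dy=(Ay+b)\,dt+dY$ with $Y(0)=0$, and that the propagator of $A=A(t)$ is bounded by $C$ on $\ell^\infty$. Duhamel's formula for $y-Y$ gives, path by path,
\begin{equation}\label{e:duh}
\sup\|y\|_\infty\le C\|y(0)\|_\infty+CT\sup\|b\|_\infty+(1+CT\sup\|A\|_\infty)\sup\|Y\|_\infty .
\end{equation}

In \eqref{e:dxi} we have $A=1+\kappa(S-1)$. Over a time interval of length $u$, the $\ell^\infty$ norm of the propagator is at most $e^{(1+C\kappa\delta)u}$ by Lemma~\ref{l:basic}(a). By Proposition~\ref{p:gap} it is also at most $N^{d/2}e^{(1-\kappa/4)u}$. We use the first bound for $u\le1$ and the second for $u\ge1$. Since $\kappa=\lgl^2$, the propagator is bounded by a constant.

Now \eqref{e:duh}, \eqref{e:mart} and Lemmas~\ref{l:basic} and \ref{l:free} give $\|\xi\|_\infty\le\lgl^6\sqrt{q_*}$ w.o.p. Integrating $\dot\zeta$ and \eqref{e:dG}, and using $r|(G\xi G)_{xy}|\le C\|\xi\|_\infty$, we bound the other two terms by $\lgl^{10}\sqrt{q_*}\ll\delta$.

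In \eqref{e:ds} we have $A=S-1$, whose propagator is bounded by $e^{C\delta T}\le2$. Hence $\|s\|_\infty\le\lgl^C(\delta+q_*^{1/4})$ w.o.p.
\end{proof}

\subsection{The top eigenfunction}

The low eigenvalues of $\mc L$ are far smaller than our errors in operator norm. The next lemma shows that this does no harm, provided that the error annihilates the constants and has bounded range.

\begin{lemma}\label{l:const}
Let $1\le R\le N/10$ be an integer. Let $X$ be real symmetric, with $X\one=0$ and $X_{xy}=0$ for $|x-y|>R$. Then $\pm X\le C\|X\|\,\Omega_R$.
\end{lemma}

\begin{proof}
Cut $\T$ into a grid of boxes with sides between $R$ and $2R$. Write $a\sim b$ if the boxes $a,b$ touch, possibly at a corner. Distinct boxes that do not touch are not coupled by $X$. Decompose a real function as $f=\bar f+\tilde f$, where $\bar f$ equals the mean $\bar f_a$ of $f$ on each box $a$. By Jensen's inequality and Plancherel,
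\[
\mc O:=\|\tilde f\|_2^2+R^d\sum_{a\sim b}(\bar f_a-\bar f_b)^2\le CR^{-d}\sum_{|x-y|\le4R}(f_x-f_y)^2\le C\langle f,\Omega_Rf\rangle .
\]
Since $X\one=0$,
\[
\one_aX\bar f=\sum_{b\sim a}(\bar f_b-\bar f_a)\one_aX\one_b,\qquad
\langle\bar f,X\bar f\rangle=-\tfrac12\sum_{a\sim b}(\bar f_a-\bar f_b)^2\langle\one_a,X\one_b\rangle ,
\]
the last sum being over ordered pairs. Hence $\|X\bar f\|_2^2\le C\|X\|^2\mc O$ and $|\langle\bar f,X\bar f\rangle|\le C\|X\|\mc O$. So each term of
$\langle f,Xf\rangle=\langle\bar f,X\bar f\rangle+2\langle\tilde f,X\bar f\rangle+\langle\tilde f,X\tilde f\rangle$
is at most $C\|X\|\mc O$ in absolute value.
\end{proof}

To control ranges we use the seminorms $[A]_n^2=\sum_{x,y}|x-y|^n|A_{xy}|^2$, $n\ge1$.

\begin{lemma}\label{l:prod}
$[AA']_n\le C_n\big([A]_n\|A'\|+\|A\|[A']_n\big)$.
\end{lemma}

\begin{proof}
Let $A^{>R}$ keep only the entries with $|x-y|>R$. Let $0\le\phi\le1$ be smooth, equal to $1$ for $|x|\le\frac14$, and supported in $|x|<\frac12$. For $0<R<N/2$ let $A_R$ have entries $\phi((x-y)/R)A_{xy}$. The Fourier coefficients of the $N$-periodization of $\phi(\cdot/R)$ have bounded $\ell^1$ norm, so $\|A_R\|\le C\|A\|$. Since $(A_RA'_R)^{>R}=0$ and $AA'-A_RA_R'=(A-A_R)A'+A_R(A'-A_R')$,
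\[
\|(AA')^{>R}\|_{\HS}\le\|A^{>R/4}\|_{\HS}\|A'\|+C\|A\|\,\|(A')^{>R/4}\|_{\HS}.
\]
For $R\geq N/2$ the left side vanishes. Square and integrate against $nR^{n-1}dR$.
\end{proof}

\subsection{Approximate transfer operator}

Introduce the diffusive length and the normalized moments
\[
L_t=\lambda^{-1}r_t^{-1/2},\qquad W_n(t)=N^{-d}\sum_{x,y}P_{xy}\Big(\frac{|x-y|}{L_t}\Big)^n .
\]

\begin{defin}
A deterministic time $t\le T$ (depending on $\lambda$ and $z$) is \emph{regular} if $\tau>t$ w.o.p.\ and, for every $\eps>0$,
\begin{enumerate}
\item[(A)] $\max_xq_x(t)\le\lambda^{2-\eps}$ w.o.p.;
\item[(B)] for each $n\ge10$, $\E\,W_n(t\wedge\tau)\le\lambda^{-\eps}$ for small $\lambda$;
\item[(C)] $\mc L(t)\ge\lambda^\eps\,\Omega_{L_t}$ w.o.p.
\end{enumerate}
\end{defin}

The time $0$ is regular, by Lemma~\ref{l:free}, \eqref{e:CT} and $L_0\asymp1/r_0$.

Say that a random matrix $A$ \emph{has range $L$} if, for all $\eps,D>0$, w.o.p.\ $|A_{xy}|\le\lambda^D$ whenever $|x-y|\ge\lambda^{-\eps}L$. For polynomially bounded matrices this property is preserved by finite sums and products. If $\tau>t$ w.o.p.\ and (B) holds, then Markov's inequality with large $n$ shows that $P(t)$ and $G(t)$ have range $L_t$.

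Fix a regular time $t_0$ and a time $t_1$ with $t_0\le t_1\le\min(T,t_0+\lgl/100)$. We work on the event $\tau>t_0$. For $t\in[t_0,t_1]$ put $\theta=e^{t_0-t}=L_{t_0}^2/L_t^2$, and define
\[
\mc L_0=\mc L(t_0),\qquad\Theta=\theta\big(\theta+(1-\theta)\mc L_0\big)^{-1},\qquad\tilde P=(1-\mc L_0)\Theta .
\]
Direct computation gives
\begin{equation}\label{e:ideal}
\frac{d\tilde P}{dt}=\tilde P^2-\tilde P,\qquad\tilde P\one=\one,\qquad\tilde P\le\Theta,\qquad1-\tilde P=\frac{\mc L_0}{\theta+(1-\theta)\mc L_0}.
\end{equation}
The matrix $\Theta$ is a normalized resolvent of a graph Laplacian, so it is symmetric and stochastic. Hence $\|\tilde P\|\le\|\tilde P\|_\infty\le2$.

\begin{lemma}\label{l:comp}
Let $X=P-\tilde P$.
\begin{enumerate}
\item[(i)] W.o.p., $\|X(t)\|\le\lambda^{1/3}$ for all $t\in[t_0,t_1\wedge\tau]$.
\item[(ii)] For deterministic $t\in[t_0,t_1]$ and real $w$ with $\|w\|_\infty\le1$, w.o.p.\ either $\tau<t$ or $\|X(t)w\|_\infty\le\lambda^{1/3}$.
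\item[(iii)] $\tilde P(t)$ has range $L_t$.
\end{enumerate}
Statements (ii) and (iii) are uniform in $t$ and $w$.
\end{lemma}

\begin{proof}
At time $t_0$ the matrix $X$ is diagonal, with entries $O(\delta)$. By \eqref{e:dP} and \eqref{e:ideal},
\[
dX=\big((P-1)X+X\tilde P\big)dt+\mc R\,dt+d\mc M .
\]

(i) By Lemma~\ref{l:basic}, \eqref{e:mart} and Gronwall's inequality, w.o.p.
\[
\|X\|\le e^{5(t_1-t_0)}\lgl^C(\delta+q_*^{1/4})\le\lambda^{1/3}.
\]

(ii) The matrices $\tilde P(u)$ commute and are known at time $t_0$. Put $w_u=\exp(\int_u^t\tilde P)\,w$, so that $\|w_u\|_\infty\le e^{2(t_1-t_0)}$. Then
\[
d(Xw_u)=(P-1)Xw_u\,du+\mc Rw_u\,du+d\mc M\,w_u .
\]
Use Lemma~\ref{l:basic}(c),(d) and \eqref{e:mart} for each entry, and then Gronwall's inequality in $\ell^\infty$ with $\|P-1\|_\infty\le3$. This gives the same bound as in (i).

(iii) Let $R=\lambda^{-\eps}L_{t_0}$, and let $\mc L'$ be the Laplacian obtained from $\mc L_0$ by deleting the edges longer than $R$. For every $D$ we have $\|\mc L_0-\mc L'\|\le\lambda^D$ w.o.p. As $\theta\ge\lambda^{1/100}$, we may replace $\mc L_0$ by $\mc L'$ in $\Theta$.

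Let $\psi(x)=|x-y|$ and $\gamma=\sqrt\theta/(2R)$. The Hermitian part of $e^{\gamma\psi}\mc L'e^{-\gamma\psi}$ differs from $\mc L'$ by a matrix of norm at most $2(\cosh\gamma R-1)\le\theta/2$. Therefore
\[
\big|\theta\big(\theta+(1-\theta)\mc L'\big)^{-1}_{xy}\big|\le2e^{-\gamma|x-y|}=2\exp\big(-\lambda^\eps|x-y|/2L_t\big).
\]
Since $\eps$ is arbitrary, $\Theta$ has range $L_t$, and so does $\tilde P$.
\end{proof}

\subsection{Induction over scales}

\begin{prop}\label{p:step}
The time $t_1$ is regular.
\end{prop}

\begin{proof}
Let $0<\eps<1/10$.

\emph{Proof of (A), and of $\tau>t_1$.}
Fix $x$, and let $p$ be the $x$-th column of $P$. For $t\le\tau$ we have $\|p\|_1\le2$ and $\|p\|_2^2=rq_x$. Put
\[
h=r^{-1}\langle p,Pp\rangle=r^2\sum_{a,y}|G_{xa}|^2|G_{ay}|^2|G_{yx}|^2 .
\]
The Hessian of $|g|^4$ on $\mathbb C=\mathbb R^2$ is at most $12|g|^2$. By \eqref{e:dG}, H\"older's inequality and Lemma~\ref{l:basic}(b), the drift of $q_x$ is therefore at most
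\begin{equation}\label{e:qdrift}
6h+4\kappa r^2\sum_y|G_{xy}|^3|(G\xi G)_{xy}|\le6h+C\kappa\delta\,q_x^{3/4}.
\end{equation}
By Cauchy--Schwarz in $y$, the rate of its martingale part is at most
\begin{equation}\label{e:qrate}
16r^3\sum_a\Big(\sum_y|G_{xy}|^3|G_{xa}G_{ay}|\Big)^2\le16\,q_xh .
\end{equation}

We always have $h\le2q_x$. When $\theta\le\lambda^{2\eps}$ we can do better. By Lemma~\ref{l:comp}(i), \eqref{e:ideal} and (C) at time $t_0$, w.o.p.\ for all such $t\le t_1\wedge\tau$,
\[
P\le\lambda^{1/3}+\theta\big(\theta+(1-\theta)\lambda^\eps\Omega_{L_{t_0}}\big)^{-1}.
\]
The symbol of the last term is at most $1$. It is at most $2\lambda^\eps$ for $|k|\ge k_0:=\lambda^{-\eps}/L_t$. The modes with $|k|<k_0$ contribute at most $Ck_0^d\|p\|_1^2$ to $\|p\|_2^2$. Since $d\ge2$, we have $k_0^d\le k_0^2=\lambda^{2-2\eps}r$. Thus
\begin{equation}\label{e:nash}
h\le3\lambda^\eps q_x+C\lambda^{2-2\eps}.
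\end{equation}

Let $Z=\log(q_x+\lambda^{2-3\eps})$. Its drift and its rate are at most $C$ during the initial period $\theta>\lambda^{2\eps}$, which has length at most $2\eps\lgl$. By \eqref{e:qdrift}--\eqref{e:nash}, both are at most $C\lambda^\eps$ afterwards. Here we used $\kappa\delta\lambda^{-1/2}\le\lambda^\eps$ and dropped the negative It\^o correction of the logarithm.

So w.o.p.\ the accumulated drift and the quadratic variation of $Z$ on $[t_0,t_1\wedge\tau]$ are at most $C\eps\lgl$, with $C$ independent of $\eps$. Apply \eqref{e:expm} with $u=\eps^{1/3}\lgl$, and (A) at time $t_0$. We obtain
\[
\mathbb P\Big(\max_x\sup_{t_0\le t\le t_1\wedge\tau}q_x>\lambda^{2-C\eps^{1/3}}\Big)\le2N^d\lambda^{c\eps^{-1/3}} .
\]
Since $\eps$ is arbitrary, for every $\eps'>0$ this supremum is at most $\lambda^{2-\eps'}$ w.o.p. Take $\eps'<\eps_0$ and use Corollary~\ref{c:stab}. All the inequalities \eqref{e:tau} then hold at time $t_1\wedge\tau$. By continuity $\tau>t_1$ w.o.p., and (A) follows.

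\emph{Proof of (B).}
Write $w_{xy}=|x-y|/L_t$. By \eqref{e:dP} and the triangle inequality, the drift of $W_n$ before $\tau$ is at most
\begin{equation}\label{e:Wdrift}
-\Big(\frac n2+1\Big)W_n+N^{-d}\sum_{a,x,y}P_{ax}P_{ay}(w_{ax}+w_{ay})^n+\frac{2\kappa r^2}{N^dL_t^n}[G]_n[G\xi G]_n .
\end{equation}
The last term is at most $C_n\kappa\delta\,W_n$, by Lemma~\ref{l:prod}.

Put $b=\lambda^{-\eps}$. By Lemma~\ref{l:comp}(ii),(iii), for each $t$, w.o.p.\ either $\tau<t$ or
\begin{equation}\label{e:tight}
\max_a\sum_{y:\,w_{ay}>b}P_{ay}\le2\lambda^{1/3}.
\end{equation}
For $u,u'\ge0$ we have $(u+u')^n\le2\max(u,u')^n+C_n\min(u,u')^n$, and so
\[
(u+u')^n\le2u^n+2u'^n+C_n\big(b^n+u^n\one_{u'>b}+u'^n\one_{u>b}\big).
\]
On the event \eqref{e:tight}, the middle term of \eqref{e:Wdrift} is thus at most $5W_n+C_nb^n$. As $n\ge10$, the whole drift is then at most $C_nb^n$. On the exceptional event it is at most $C_nN^n$, which contributes negligibly to the expectation. The stopped martingale part has mean zero. Hence
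\[
\E\,W_n(t_1\wedge\tau)\le\E\,W_n(t_0\wedge\tau)+C_n\lgl\,\lambda^{-n\eps},
\]
and (B) follows because $\eps$ is arbitrary.

\emph{Proof of (C).}
Let $t=t_1$. The function $l\mapsto l/(\theta+(1-\theta)l)$ is operator monotone on $[0,\infty)$, and is at least $\frac12\min(1,l/\theta)$. By \eqref{e:ideal} and (C) at time $t_0$, w.o.p.
\begin{equation}\label{e:low}
1-\tilde P\ge\tfrac12\lambda^\eps\,\Omega_{L_{t_1}} .
\end{equation}
Consider $Y=\mc L(t_1)-(1-\tilde P)$. It is symmetric and satisfies $Y\one=0$ \emph{exactly}. By Lemmas~\ref{l:basic}(a) and \ref{l:comp}(i), $\|Y\|\le2\lambda^{1/3}$ w.o.p. By (B), just proved, and Lemma~\ref{l:comp}(iii), it has range $L_{t_1}$.

Let $R=\lceil\lambda^{-\eps}L_{t_1}\rceil$. Write $Y=Y'+Y''$, where $Y''$ consists of the entries with $|x-y|>R$ and of the diagonal that makes $Y''\one=0$. W.o.p.\ $\|Y''\|\le\lambda N^{-2}$, so $\pm Y''\le\lambda\Omega_{L_{t_1}}$. Lemma~\ref{l:const} gives
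\[
\pm Y'\le C\lambda^{1/3}\Omega_R\le C\lambda^{1/3-2\eps}\Omega_{L_{t_1}} .
\]
Since $1/3-2\eps>\eps$, both errors are small compared with \eqref{e:low}. This proves (C).
\end{proof}

After at most $\lceil100K\rceil$ applications of Proposition~\ref{p:step} we conclude:

\begin{cor}\label{c:end}
W.o.p.\ $\tau=\infty$, and $G(T)$ has range $L_T\asymp\lambda^{-1}\eta^{-1/2}$.
\end{cor}

\section{Proof of Theorem~\ref{t:3} away from the real axis}\label{s:away}

Let $G^\T=(\Delta+B(T)-z)^{-1}$, the resolvent of the Anderson model on $\T$. Put $A=r_*(m-\zeta(T))$, a diagonal matrix. On the event $\tau=\infty$ we have $\|A\|\,\|G(T)\|\le C\delta$, so
\begin{equation}\label{e:neum}
G^\T=\sum_{j\ge0}G(T)\big(AG(T)\big)^j=G(T)+G(T)A'G(T),\qquad\|A'\|\le2r_*\delta .
\end{equation}
The second expression, Lemma~\ref{l:basic}(a) and Corollary~\ref{c:stab} give
\[
\max_{x,y}|G^\T_{xy}-G_{xy}(0)|\le C\delta\quad\text{w.o.p.}
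\]
In the first expression each term has range $L_T$, and the terms with $j\ge J$ have total norm at most $Cr_*^{-1}(C\delta)^J$. Hence $G^\T$ has range $L_T$.

Next let $\varphi$ be a deterministic unit vector, and put $g(t)=\langle\varphi,G(t)\varphi\rangle$. By \eqref{e:ward}, for $t\le\tau$,
\[
r\|G\varphi\|_2\,\|G^*\varphi\|_2\le C\,\Im g .
\]
So by \eqref{e:dG} the drift of $g$ has modulus at most $C\kappa\delta\,\Im g$. For $a(t)=\E\,g(t\wedge\tau)$ this gives
\[
|a(t)-a(0)|\le C\kappa\delta\int_0^t\Im a(u)\,du .
\]
Gronwall's inequality yields $|a(T)-g(0)|\le C\kappa\delta T\,\Im g(0)$.

Similarly, \eqref{e:neum} gives $|\langle\varphi,G^\T\varphi\rangle-g(T)|\le C\delta\,\Im g(T)$ when $\tau=\infty$. The event $\tau\le T$ contributes less than any power of $\lambda$ to the expectations, while $\Im g(0)\ge c\lambda^2$. Thus
\begin{equation}\label{e:avT}
\big|\E\langle\varphi,G^\T\varphi\rangle-g(0)\big|\le\lgl^4\delta\,\Im g(0).
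\end{equation}

It remains to pass to $\Z^d$. We may assume $x=0$. By \eqref{e:CT} and the resolvent identity, $G_{0y}(z)-G^\T_{0y}$ is smaller than any power of $\lambda$ for $|y|\le N/4$, if the two potentials agree on a fundamental domain centred at $0$. The entries with $|y|>N/4$ have a negligible sum in both settings. The same holds for the free resolvent. Since $\eps_0$ was arbitrary, \eqref{e:loc} and \eqref{e:range} follow.

Taking for $\varphi$ a plane wave in \eqref{e:avT} gives \eqref{e:av} for $k\in\frac{2\pi}N\Z^d$. By \eqref{e:CT}, the functions of $k$ in \eqref{e:av} have Lipschitz constants at most $C\eta^{-d-2}\le C\lambda^{-5K}$. As $N\geq\lambda^{-10K}$, the estimate extends to all $k$. \qed

\section{Contour deformation}\label{s:deform}

A shift of the energy by $h$ is a shift of the potential. For a function of $n$ Gaussian variables it costs a factor $\exp(n|h|^2/2\lambda^2)$. By \eqref{e:range}, a resolvent entry at height $\eta$ essentially depends on $n\approx(\lambda^{-1}\eta^{-1/2})^d$ variables. If $d<4$ and $\eta$ is a sufficiently high power of $\lambda$, we can therefore afford $|h|=2\eta$, which takes us across the real axis.

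\subsection{Choice of the scales}

Let $\alpha$ be as in Theorem~\ref{t:2}, and choose $\alpha'$ with $\frac{4+2d}{4-d}<\alpha'<\alpha$. Set
\[
\eta_1=\lambda^{\alpha'},\qquad z_1=E+i\eta_1,\qquad\ell=\lceil\lambda^{-1-\eps}\eta_1^{-1/2}\rceil .
\]
Since $1+\frac d2(1+\frac{\alpha'}2)<\alpha'$, we can fix $\eps>0$ such that, for small $\lambda$,
\begin{equation}\label{e:scales}
2\eta_1\le\lambda\,\ell^{-d/2},\qquad\ell\le\lambda^{-1-\alpha/2}.
\end{equation}

Let $\Lambda$ be an arbitrarily large torus whose side is a multiple of $3\ell$. Tile it by cubes of side $\ell$. Cubes are adjacent if they touch, possibly at a corner. Let $Q^+$ be the union of the cube $Q$ and the adjacent ones.

For $A\subset\Lambda$ let $G^A$ be the resolvent at $z_1$ of the restriction of $H$ to $A$, extended by zero. For $x\in A$ the resolvent identity reads
\begin{equation}\label{e:gre}
G^\Lambda_{xy}=G^A_{xy}+\sum_{x'\notin A}t^A(x,x')\,G^\Lambda_{x'y},\qquad t^A(x,x')=-\sum_{p\in A,\ p\sim x'}G^A_{xp}.
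\end{equation}
By \eqref{e:CT}, both $|G^A_{xy}|$ and $\sum_{x'}|t^A(x,x')|$ are at most $M:=C\eta_1^{-d-1}$.

Call a cube $Q$ \emph{good} if $\sum_{x'}|t^{Q^+}(x,x')|\le\lambda/(2M)$ for all $x\in Q$, and \emph{bad} otherwise. This depends only on the potential in $Q^+$.

\begin{lemma}\label{l:bad}
For small $\lambda$, the probability that all cubes of a given family $Y$ are bad is at most $\lambda^{2|Y|/3^d}$.
\end{lemma}

\begin{proof}
Regard $A=Q^+$ as a subset of $\Z^d$. Let $x\in Q$, and let $p\in A$ have a neighbour outside $A$. Then
\[
G^A_{xp}=G_{xp}(z_1)+\sum_{u\notin A,\ u'\in A,\ u\sim u'}G_{xu}(z_1)\,G^A_{u'p},
\]
and $|x-p|,|x-u|\ge\ell$. By \eqref{e:range} with large $D$, the cube $Q$ is bad with probability at most $\lambda^2$. Cubes whose coordinates agree modulo $3$ are good or bad independently, and one of these $3^d$ classes contains at least $|Y|/3^d$ members of $Y$.
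\end{proof}

\subsection{Expansion in local terms}

\begin{prop}\label{p:local}
For $x,y\in\Lambda$ there is a decomposition $G^\Lambda_{xy}=\sum_XF_X$ over connected families $X$ of cubes that cover $x$ and $y$. Each $F_X$ depends on the potential in a deterministic set of at most $5^d|X|$ cubes, and
\[
(\E|F_X|^2)^{1/2}\le8M^3\lambda^{-1}\big(2\lambda^{3^{-d}}\big)^{|X|}.
\]
\end{prop}

\begin{proof}
Call a site good or bad according to its cube. For a good site $u\in Q$ let $A(u)=Q^+$. For a bad site let $A(u)$ be the connected component of bad cubes that contains it.

Iterate \eqref{e:gre} with these sets. The terms are indexed by walks $x=x_0,x_1,\dots,x_k$, with weights
\[
\prod_{i<k}t^{A(x_i)}(x_i,x_{i+1})\cdot G^{A(x_k)}_{x_ky}.
\]
In a walk of nonzero weight no two consecutive sites are bad. So for walks with $g$ good sites there are at most $2^{g+1}$ patterns of good and bad sites, and each has at most $g+1$ bad sites. Summing over the successive steps, we find that these walks have total absolute weight at most
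\[
2^{g+1}M^{g+2}\Big(\frac\lambda{2M}\Big)^{g-1}=4M^3\lambda^{g-1}.
\]
The same estimate shows that the remainder of the iteration tends to zero. Hence the expansion converges absolutely to $G^\Lambda_{xy}$.

Let $F_X$ be the sum over the walks with $\bigcup_iA(x_i)=X$. It vanishes unless $X$ is connected and covers $x$ and $y$. It is determined by the potential in $X$ and by the types of the cubes in or adjacent to $X$. So it depends only on the cubes within distance $2$ of $X$.

Let $Y$ be the set of bad cubes in $X$. The good cubes of $X$ are covered by the sets $A(x_i)$ with $x_i$ good, so $|X|-|Y|\le3^dg$. Thus $|F_X|\le8M^3\lambda^{-1}\lambda^{(|X|-|Y|)/3^d}$. Square this bound, sum over the $2^{|X|}$ possible sets $Y$, and use Lemma~\ref{l:bad}.
\end{proof}

\subsection{Proofs of the theorems on the real axis}

\begin{proof}[Proof of Theorem~\ref{t:2}]
For $A\subset\Lambda$ and $h\in\mathbb C$ put
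\[
w_A(h)=\prod_{u\in A}\exp\Big(\frac{hv_u}\lambda-\frac{h^2}{2\lambda^2}\Big).
\]
Gaussian integration gives
\begin{equation}\label{e:w}
\E\,w_A(h)=1,\qquad\E|w_A(h)|^2=\exp\big(|A|\,|h|^2/\lambda^2\big).
\end{equation}
Let $\mc G^\Lambda(z)$ be the averaged resolvent on $\Lambda$. If $z_1-z$ is real, a translation of the Gaussian variables gives
\[
\mc G^\Lambda_{xy}(z)=\E\big[G^\Lambda_{xy}\,w_\Lambda(z_1-z)\big].
\]
The right side is an entire function of $z$, so it is the analytic continuation of the left side.

Insert the decomposition of Proposition~\ref{p:local}. By the first identity in \eqref{e:w}, the sites on which $F_X$ does not depend integrate to exactly $1$. For $|z-z_1|\le2\eta_1$, the product over the remaining sites has $L^2$ norm at most $C^{|X|}$, by \eqref{e:w} and \eqref{e:scales}. There are at most $C^n$ connected families of $n$ cubes covering $x$, and such a family can cover $y$ only if $n\ge|x-y|/\ell$. By Cauchy--Schwarz,
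\[
|\mc G^\Lambda_{xy}(z)|\le8M^3\lambda^{-1}\sum_{n\ge|x-y|/\ell}\big(C\lambda^{3^{-d}}\big)^n\le\lambda^{-C(\alpha)}e^{-|x-y|/\ell},
\]
uniformly in $\Lambda$.

By \eqref{e:CT}, $\mc G^\Lambda_{xy}\to\mc G_{xy}$ in the upper half-plane as $\Lambda$ grows. Vitali's theorem extends the convergence, and the bound, to the disc $|z-z_1|<2\eta_1$. This disc contains $|z-E|<\lambda^\alpha$, and $1/\ell\ge\lambda^{1+\alpha/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Apply Theorem~\ref{t:2} with $\alpha=11$. It shows that $\hat{\mc G}(k,\cdot)$ is analytic and bounded by $\lambda^{-C}$ in the disc $|z-E|<\lambda^{11}$, uniformly in $k$. By Cauchy's estimate there is a fixed $K\ge14$ such that
\[
|\hat{\mc G}(k,E+i0)-\hat{\mc G}(k,E+i\lambda^K)|\le\lambda^{10}.
\]
Put $b(k)=(\omega(k)-E-\lambda^2m(E))^{-1}$. Then $\Im b=\lambda^2|b|^2\,\Im m\ge c\lambda^2$. Replacing $E$ by $E+i\lambda^K$ in $b$, with $m$ fixed, changes it by at most $C\lambda^{K-4}$. So \eqref{e:av}, with this $K$ and with $\eps/2$ in place of $\eps$, gives
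\begin{equation}\label{e:final}
|\hat{\mc G}(k,E+i0)-b(k)|\le2\lambda^{1-\eps/2}\,\Im b(k).
\end{equation}
We may assume $\eps<1$. Then $|\hat{\mc G}|\ge|b|/2$, and
\[
|\Sigma(k,E+i0)-\lambda^2m(E)|=\frac{|\hat{\mc G}-b|}{|\hat{\mc G}|\,|b|}\le C\lambda^{3-\eps/2}.
\]
Finally, integrate \eqref{e:final} over $k$. The normalized integral of $b$ is $G^0_{00}(E+\lambda^2m)=m+O(\lambda^2)$. Hence $|\mc G_{00}(E+i0)-m(E)|\le C\lambda^{1-\eps/2}$, and taking imaginary parts gives the bound on $\rho_\lambda-\rho_0$.
\end{proof}

\end{document}
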